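\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}
\newcommand{\tX}{\tilde X}\newcommand{\Xb}{X^{\mathrm{buf}}}
\newcommand{\Vm}{V^{\mathrm{main}}}\newcommand{\Vr}{V^{\mathrm{res}}}
\newcommand{\Prb}{\mathbb P}\newcommand{\Exp}{\mathbb E}

\title{A sharp blow-up lemma for random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
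The sparse blow-up lemma of Allen, B\"ottcher, H\`an, Kohayakawa and Person embeds spanning graphs of maximum degree $\Delta$ into super-regular subgraphs of $G(n,p)$ when $p\ge C(\log n/n)^{1/\Delta}$. We show that for every $\Delta\ge3$ it suffices to have $p\ge Cn^{-2/(\Delta+3)}$, which is best possible up to the value of $C$. For $D$-degenerate graphs of bounded degree, $D\ge2$, we need only $p\ge Cn^{-1/(D+1)}$.

Our lemma allows one to prescribe the images of linearly many well-separated vertices. It does not allow the general image restrictions of the original lemma, and we show that with those the exponent $1/\Delta$ cannot be improved. We give applications to universality and to Maker--Breaker games.
\end{abstract}

\maketitle

\section{Introduction, applications, results and proof overview}

\subsection{Introduction}
The blow-up lemma of Koml\'os, S\'ark\"ozy and Szemer\'edi~\cite{KSS} is the standard tool for embedding spanning graphs of bounded degree into dense regular partitions. Allen, B\"ottcher, H\`an, Kohayakawa and Person~\cite{ABHKP} extended it to subgraphs of the random graph $G(n,p)$. For graphs of maximum degree $\Delta$ their lemma needs $p\ge C(\log n/n)^{1/\Delta}$, and for $D$-degenerate graphs it needs in general $p\ge C(\log n/n)^{1/(2D+1)}$.

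The first bound is the natural limit for embedding one vertex at a time, since below it a typical set of $\Delta$ vertices has almost no common neighbours. The known obstruction appears much later. When $p$ is a small multiple of $n^{-2/(\Delta+3)}$, one can destroy all copies of $K_{\Delta+1}$ at one vertex without affecting regularity. The concluding remarks of~\cite{ABHKP} raise the question whether the blow-up lemma holds down to this point.

Two related problems have recently been taken past the vertex-by-vertex barrier, using a container theorem of Campos and Cheng~\cite{CC} which builds on work of Campos and Samotij~\cite{CS}. Campos, Dahia, Marciano and Mota~\cite{CDMM} showed that for $p\ge Cn^{-2/(\Delta+2)}$, in any colouring of $G(n,p)$ with a bounded number of colours, one colour contains all graphs of maximum degree $\Delta$ on $cn$ vertices. Campos, Morris, Morris and Riordan~\cite{CMMR} showed that for $p\ge n^{-2/(\Delta+2)+\eps}$ the graph $G(n,p)$ itself contains all spanning graphs of maximum degree $\Delta$. A blow-up lemma has to deal with a spanning graph and an adversarial subgraph at once, and the obstruction above shows that the threshold is then different. For clique factors this threshold was reached by Liebenau and Nenadov~\cite{LN}, in their work on Maker--Breaker games.

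Here we prove a blow-up lemma for $p\ge Cn^{-2/(\Delta+3)}$ and all graphs of maximum degree $\Delta\ge3$. The same proof improves the bound for degenerate graphs.

\subsection*{Organisation}
The rest of this section gives two applications, the main theorem and an outline of its proof. Section~\ref{sec:tools} collects tools. Section~\ref{sec:count} proves a counting lemma for rooted graphs, and Section~\ref{sec:proof} proves the blow-up lemma. The applications are derived in Section~\ref{sec:app}, and optimality is discussed in Section~\ref{sec:concl}.

\subsection*{Notational remarks}
Throughout, $n$ is large, $0<p<1$, and a.a.s.\ means with probability tending to one. We ignore rounding where it is harmless. We write $N_G(v;U)$ for the set of neighbours of $v$ in $U$ and $\deg_G(v;U)$ for its size. The number of edges inside a vertex set $Y$ is $e(Y)$. We often identify a graph with its edge set.

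\subsection{Applications}
Let $\cH(n,\Delta)$ be the family of $n$-vertex graphs of maximum degree at most $\Delta$. A graph is \emph{$\cH(n,\Delta)$-universal} if it contains all of them. Our first application is a resilient form of universality.

\begin{theorem}\label{thm:univ}
For each $\Delta\ge3$ there are $\gamma,C>0$ such that, if $p\ge Cn^{-2/(\Delta+3)}$, then a.a.s.\ $\Gamma=G(n,p)$ has the following property. Every spanning subgraph of $\Gamma$ which omits at most $\gamma pn$ edges at each vertex, and at most $\gamma p^3n^2$ edges inside each neighbourhood $N_\Gamma(v)$, is $\cH(n,\Delta)$-universal.
\end{theorem}

In the \emph{$\cH(n,\Delta)$-universality game with bias $b$}, Maker and Breaker alternately claim one and $b$ edges of $K_n$, respectively, and Maker wins if her graph becomes $\cH(n,\Delta)$-universal. Determining the largest bias for which she wins is one of the open problems in~\cite{ABHKP}. Allen, B\"ottcher, Kohayakawa, Naves and Person~\cite{ABKNP} proved that she wins for $b\le c(n/\log n)^{1/\Delta}$.

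\begin{theorem}\label{thm:game}
For each $\Delta\ge3$ there is $c>0$ such that, for large $n$, Maker wins the $\cH(n,\Delta)$-universality game on $K_n$ with any bias $b\le cn^{2/(\Delta+3)}$.
\end{theorem}

When $\Delta+1$ divides $n$ this is the right order of magnitude, because the $K_{\Delta+1}$-factor game has threshold bias of order $n^{2/(\Delta+3)}$ by~\cite{LN}.

\subsection{Statements of the results}
A pair $(U,W)$ of disjoint vertex sets is \emph{$(\eps,d,p)$-regular} in $G$ if $e_G(U',W')\ge(d-\eps)p|U'||W'|$ for all $U'\subseteq U$ and $W'\subseteq W$ with $|U'|\ge\eps|U|$ and $|W'|\ge\eps|W|$. Subsets of $U$ and $W$ of relative size at least $a$ then form an $(\eps/a,d,p)$-regular pair; we refer to this as \emph{slicing}.

\begin{definition}[Light graphs]\label{def:light}
Let $m>2$. A graph $H$ is \emph{$m$-light} if
\begin{enumerate}[label=(\alph*)]
\item $\Delta(H)\le 2m-3$, or
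\item $e(F)-1\le(m-1)(v(F)-2)$ for every subgraph $F\subseteq H$ with at least one edge.
\end{enumerate}
\end{definition}

Graphs of maximum degree $\Delta\ge2$ are $\frac{\Delta+3}2$-light by~(a). For $D\ge2$, all $D$-degenerate graphs have $2$-density at most $D$, so they are $(D+1)$-light by~(b). Every subgraph $F$ of an $m$-light graph which has an edge satisfies
\begin{equation}\label{eq:m2}
e(F)-1\le(m-\tfrac12)(v(F)-2).
\end{equation}
To see this in case~(a), fix an edge $e$. Charge each other edge meeting $e$ to its end outside $e$, and split every remaining edge equally between its ends. Each vertex outside $e$ receives at most $(2m-3+2)/2$.

We work with graphs $G\subseteq\Gamma$ and $H$ with partitions $V(G)=V_0\cup\dots\cup V_r$ and $V(H)=X_0\cup\dots\cup X_r$. The vertices of $X_0$ are \emph{pinned}, meaning that their images will be prescribed. For $y\in X_j$ with $j\ge1$ we put $V(y)=V_j$. An edge between $X_i$ and $X_j$ \emph{goes along} a graph $R$ on $[r]$ if $ij\in E(R)$.

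\begin{definition}[Hosting]\label{def:host}
Let $x\in V(H)$ have no pinned vertex at distance one or two. A vertex $v$ of $G$ \emph{hosts} $x$ if for every $y\in N_H(x)$ we have
\[\deg_G(v;V(y))\ge(d-\eps)\max\bigl\{p|V(y)|,\tfrac12\deg_\Gamma(v;V(y))\bigr\},\]
and for every $z\in N_H(y)\setminus\{x\}$ the following pair is $(\eps,d,p)$-regular in $G$:
\[\bigl(N_\Gamma(v;V(y)),V(z)\bigr)\ \text{ if }z\notin N_H(x),\qquad
\bigl(N_\Gamma(v;V(y)),N_\Gamma(v;V(z))\bigr)\ \text{ if }z\in N_H(x).\]
\end{definition}

These conditions are the super-regularity and the one- and two-sided inheritance of~\cite{ABHKP}, stated for a single vertex.

\begin{theorem}[Blow-up lemma for $G(n,p)$]\label{thm:main}
For all $\Delta,\Delta_{R'}\in\mathbb N$, $m>2$, $\alpha,d\in(0,1]$ and $\kappa>1$ there is $\eps>0$ such that for every $r_1$ there is $C$ for which the following holds. If
\[p\ge Cn^{-1/m},\]
then a.a.s.\ $\Gamma=G(n,p)$ has the following property.

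Let $R'\subseteq R$ be graphs on $[r]$ with $r\le r_1$ and $\Delta(R')\le\Delta_{R'}$. Let $G\subseteq\Gamma$ and $H$ be partitioned as above, with $|X_i|=|V_i|$ and $n/(\kappa r_1)\le|V_i|\le\kappa|V_j|$ for all $i,j\in[r]$. Let $\varphi_0\colon X_0\to V_0$ be a bijection. For $i\in[r]$ let $\tX_i\subseteq X_i$ be a set of at least $\alpha|X_i|$ vertices, all at distance at least three from $X_0$. Suppose that
\begin{enumerate}[label=\textup{(B\arabic*)}]
\item $H$ is $m$-light, $\Delta(H)\le\Delta$, every edge of $H-X_0$ goes along $R$, and every edge with an end in $N_H(x)$ for some $x\in\bigcup_i\tX_i$ goes along $R'$;
\item $(V_i,V_j)$ is $(\eps,d,p)$-regular in $G$ for each $ij\in E(R)$, and each $v\in V_i$ hosts each $x\in\tX_i$;
\item $|X_0|\le n/C$, the vertices of $X_0$ have pairwise distance at least $C$, and $\varphi_0(x)$ hosts $x$ for each $x\in X_0$.
\end{enumerate}
Then $\varphi_0$ extends to an embedding of $H$ into $G$ which maps each $X_i$ onto $V_i$.
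\end{theorem}

Take $X_0=\emptyset$ and $m=(\Delta+3)/2$. Then (B1) and (B2) follow from hypotheses (BUL1) and (BUL2) of the blow-up lemma for $G(n,p)$ in~\cite{ABHKP}. So that lemma, without image restrictions, holds for $p\ge Cn^{-2/(\Delta+3)}$. This improves the exponent for every $\Delta\ge4$ and removes the logarithm for $\Delta=3$. As in~\cite{ABHKP}, the constant $\eps$ does not depend on the number of clusters. Taking $m=D+1$ gives the bound for degenerate graphs, with no condition on the vertex order or on the degrees of the vertices in $\tX_i$.

\subsection{Proof overview}
Suppose that there is no embedding. We set aside a sparse random subgraph $G_1$ of $G$ and apply the Campos--Cheng theorem to the sets $E(H')\setminus E(G_1)$, where $H'$ runs over the potential copies of $H$. This gives a dense graph $K\supseteq G$, which inherits regularity from $G$, and a family of forbidden edge sets of small total weight. We obtain a contradiction by embedding $H$ into $K$ so that no forbidden set appears outside $G_1$. A few vertices are exceptional, because they have low degree in $K$ or lie in too many forbidden sets. We cover these by bounded pieces of $H$, called gadgets, using only edges of $G_1$. The use of an auxiliary graph $G_1$, and of gadgets without dense extensions, follows~\cite{CMMR}; sets without dense extensions also appear in~\cite{AB}.

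Two new ingredients are needed because $G$ is adversarial. The first is a counting lemma for copies of a fixed graph through a given vertex $v$. The usual sparse counting lemma~\cite{CGSS} does not give the right threshold here, because the edges involved live on three scales: there are about $p^3n^2$ edges inside $N(v)$, about $p^2n^2$ leaving it, and about $pn^2$ elsewhere. We replace the sparse pairs by dense ones, one at a time, by approximating dual functions with random samples. This idea goes back to Conlon and Gowers~\cite{CG}; see also Nenadov~\cite{Nen1,Nen2}. The difficulty is that the dense graphs created on the largest scale carry too much information for a union bound on the next. We therefore compress them a second time, by sampling vertices.

The second ingredient is a spanning embedding into $K$ which avoids the forbidden sets. Since $K$ is not complete, the local lemma for random injections used in~\cite{CMMR} is not available. We use a random greedy algorithm modelled on those of~\cite{KSS,ABHKP}, which draws a bounded list of options at each step. A sunflower argument shows that every list contains a harmless option.

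\section{Tools and preparation}\label{sec:tools}

\subsection{Tools}
We use two forms of Chernoff's inequality. If $X$ is a sum of independent indicators and $\Exp X\le\mu$, then $\Prb(X\ge2\mu+t)\le2^{-t}$. If $X$ is a sum of $N$ indicators, each equal to one with probability at least $\mu/N$ given the earlier ones, then $\Prb(X\le\mu/2)\le e^{-\mu/8}$.

\begin{theorem}[Campos and Cheng {\cite[Theorem~1.1]{CC}}]\label{thm:CC}
Let $\cH$ be a hypergraph on $N$ vertices and let $0<q<\delta<1/2$. Each independent set $I$ has a \emph{fingerprint} $S\subseteq I$ with $|S|\le2^8qN(\log N)^2/\delta$ and a \emph{container} $K\supseteq I$, determined by $\cH$, $q$, $\delta$ and $S$, with the following property. There is a family $\cB$ of non-empty sets with $\sum_{B\in\cB}q^{|B|}\le\delta qN$ such that every edge of $\cH$ inside $K$ contains a member of $\cB$.
\end{theorem}

\begin{theorem}[Gerke, Kohayakawa, R\"odl and Steger {\cite[Theorem~3.6]{GKRS}}]\label{thm:GKRS}
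For all $d,\eps'>0$ there are $\eps,C>0$ such that the following holds. If $(U,W)$ is $(\eps,d,p)$-regular and $U'$ is a uniformly random subset of $U$ of size $w\ge C/p$, then $(U',W)$ is $(\eps',d,p)$-regular with probability at least $1-2^{-w}$.
\end{theorem}

\subsection{Properties of the ambient graph}
Let $\Gamma=G(n,p)$. The next two lemmas are standard, and we include their short proofs. The first is the deletion lemma of R\"odl and Ruci\'nski~\cite{RR}.

\begin{lemma}\label{lem:del}
Consider an indexed family of sets of $s\ge1$ pairs each, of which in expectation at most $\mu$ lie in $\Gamma$. With probability at least $1-2^{-t}$ one can delete at most $st$ edges from $\Gamma$ so that at most $2\mu$ of the sets remain.
\end{lemma}
\begin{proof}
If this is impossible, a greedy choice gives more than $(2\mu)^t$ sequences of $t$ pairwise disjoint sets lying in $\Gamma$. The expected number of such sequences is at most $\mu^t$.
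\end{proof}

The second is the union bound which usually accompanies containers (compare~\cite[Lemma~10.3]{ST}).

\begin{lemma}\label{lem:short}
For each $\beta>0$ there is $\theta_0=\theta_0(\beta)>0$ such that the following holds. Let $E$ be a set of at most $M$ pairs, and for each $S\subseteq E$ let $\cD(S)$ be a family of at most $e^{\theta_0pM}$ subsets of $E$. With probability at least $1-e^{-\theta_0pM}$ we have
\[|D\cap\Gamma|\le2p|D|+\beta pM\]
for all $S\subseteq E\cap\Gamma$ with $|S|\le\theta_0pM$ and all $D\in\cD(S)$.
\end{lemma}
\begin{proof}
Let $\theta_0\le\beta/2$. Given that $S\subseteq\Gamma$, the set $D\setminus S$ contains more than $2p|D|+\beta pM/2$ edges with probability at most $2^{-\beta pM/2}$. Also $\sum_Sp^{|S|}\le\sum_{s\le\theta_0pM}(pM)^s/s!\le(e/\theta_0)^{\theta_0pM}$. A union bound finishes the proof if $\theta_0$ is small.
\end{proof}

\begin{lemma}\label{lem:gnp}
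Fix $k\in\mathbb N$ and $\gamma>0$. Then a.a.s.\ the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every graph $F$ with at most $k$ vertices and every $S\subseteq V(F)$, each injection $S\to[n]$ extends to at most $(\log n)^{3k}\max_{S\subseteq Y\subseteq V(F)}n^{v(F)-|Y|}p^{e(F)-e(Y)}$ embeddings of $F$ into $\Gamma$.
\item If $|U|\le\gamma n$, then fewer than $\lceil1/(\gamma p)\rceil$ vertices have at least $10\gamma pn$ neighbours in $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $M$ be the maximum, let $t=\lceil\log^2n\rceil$, and let $X$ count the extensions which send all edges not inside $S$ to $\Gamma$. Choose $t$ extensions in turn. For each, let $Y$ consist of $S$ and the vertices mapped to previously used vertices. There are at most $2^k(tk)^k$ choices for $Y$ and its image, and the edges not inside $Y$ go to new pairs. Hence $\Exp X^t\le(2^k(tk)^kM)^t$. By Markov's inequality, $X>2^{k+1}(tk)^kM$ with probability at most $2^{-t}$, and a union bound applies.

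(b) Let $|T|=\lceil1/(\gamma p)\rceil$ and $\mu=\gamma pn|T|\ge n$. If every vertex of $T$ has at least $10\gamma pn$ neighbours in $U$, then at least $5\mu$ edges join $T$ to $U$. This has probability at most $2^{-3n}$, and there are at most $4^n$ pairs $(T,U)$.
\end{proof}

\subsection{Avoiding conflicts}
Given positive weights $\pi$ on a set $\Omega$, we write $\pi(\sigma)=\prod_{a\in\sigma}\pi(a)$ for the \emph{weight} of $\sigma\subseteq\Omega$. A random set $\cL\subseteq\Omega$ is \emph{$\pi$-spread} if $\Prb(\sigma\subseteq\cL)\le\pi(\sigma)$ for all $\sigma$.

\begin{lemma}\label{lem:conf}
For all $s,b\in\mathbb N$ and $\eta>0$ there is $L$ such that the following holds. Let $|\Omega|\le n^b$, and let at most $n^b$ subsets of $\Omega$ be designated as \emph{classes}. Let $\cC$ be a family of non-empty subsets of $\Omega$ of size at most $s$. Suppose that for each class, the members of $\cC$ meeting it have total weight at most $n^{-\eta}$. Then there is a family $\cC'$ of non-empty sets of size at most $s$ such that
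\begin{enumerate}[label=\textup{(\alph*)}]
\item every member of $\cC$ contains a member of $\cC'$;
\item if $\cL$ is $\pi$-spread, then a.a.s.\ each class meets fewer than $L$ of the members of $\cC'$ contained in $\cL$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\delta=n^{-\eta}$ and $w(\tau)=\sum_{\sigma\in\cC,\,\sigma\supseteq\tau}\pi(\sigma\setminus\tau)$. Call a non-empty set $\tau$ \emph{heavy} if $w(\tau)\ge\delta^{1-|\tau|/s}$, and let $\cC'$ consist of the minimal heavy sets. Members of $\cC$ are heavy, so (a) holds. If $\tau\ne\emptyset$ is not heavy, then
\[\sum_{\tau'\in\cC',\,\tau'\supsetneq\tau}\pi(\tau'\setminus\tau)\le\delta^{-1+(|\tau|+1)/s}\sum_{\tau'\supsetneq\tau}\pi(\tau'\setminus\tau)w(\tau')\le\delta^{-1+(|\tau|+1)/s}\,2^sw(\tau)\le2^s\delta^{1/s}.\]
In the same way, the members of $\cC'$ meeting a given class have total weight at most $\delta^{-1+1/s}2^s\delta=2^s\delta^{1/s}$.

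Let $L=s\cdot s!\,t^s$ for a large constant $t$. Suppose that $L$ members of $\cC'$ in $\cL$ meet one class. By the sunflower lemma~\cite{ER}, some $t$ of them have the same size and the same pairwise intersection $\tau$. Either $\tau$ is empty, or it is a proper subset of a minimal heavy set and so is not heavy. The petals are disjoint, so for a given class and a given $\tau$ this has probability at most $(2^s\delta^{1/s})^t$. There are $n^{O(1)}$ choices of the class and of $\tau$, so (b) holds for large $t$.
\end{proof}

\section{The rooted counting lemma}\label{sec:count}

\begin{lemma}[Rooted counting lemma]\label{lem:count}
For all $m>2$, $k\in\mathbb N$ and $d\in(0,1]$ there is $\eps>0$ such that for each $\gamma\in(0,1]$ there are $\xi,C>0$ for which the following holds a.a.s.\ in $\Gamma=G(n,p)$ when $p\ge Cn^{-1/m}$.

Let $F$ be $m$-light with at most $k$ vertices, and let $x\in V(F)$, $v\in[n]$ and $G\subseteq\Gamma$. Let $W_y$, for $y\in V(F)\setminus\{x\}$, be disjoint subsets of $[n]\setminus\{v\}$. Suppose that $W_y\subseteq N_G(v)$ and $|W_y|\ge\gamma pn$ for $y\in N_F(x)$, that $|W_y|\ge\gamma n$ for all other $y$, and that $(W_y,W_z)$ is $(\eps,d,p)$-regular in $G$ for each edge $yz$ of $F-x$. Then there are at least $\xi n^{v(F)-1}p^{e(F)}$ embeddings of $F$ into $G$ which send $x$ to $v$ and each other $y$ into $W_y$.
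\end{lemma}

\begin{proof}
Put
\[d_0=\frac d6,\quad\eps=\frac{d_0^k}{2k},\quad a=\frac{d_0^k\gamma}2,\quad\beta=\min\Bigl\{\frac{d\eps^2\gamma^2}{100},\frac{a^k}{10}\Bigr\},\quad\theta=\frac{\theta_0(\beta)}{12k^6}.\]
Then choose $\xi$ small and $C$ large. Fix $F$, $x$ and $v$, and expose $N=N_\Gamma(v)$. With probability $1-o(1/n)$ we have $|N|\le2pn$. We show that the conclusion then fails with probability $o(1/n)$ over the pairs avoiding $v$. Note that $p^2n/\log n\to\infty$, as $m>2$.

\smallskip\noindent\emph{Setup.}
Let $A=N_F(x)$ and $Z=V(F)\setminus(A\cup\{x\})$. For $y\in A$ put $\Omega_y=N$ and $n_y=pn$. For $y\in Z$ put $\Omega_y=[n]\setminus\{v\}$ and $n_y=n$. An edge of $F-x$ has \emph{type} $j$ if $j$ of its ends lie in $Z$. Let $E_2$ be the set of pairs avoiding $v$, let $E_1$ consist of those meeting $N$, and let $E_0$ consist of those inside $N$. Then $|E_j|\le M_j$, where $M_2=n^2$, $M_1=2pn^2$ and $M_0=2p^2n^2$. If $yz$ has type $j$, then all pairs between $W_y$ and $W_z$ lie in $E_j$, and $M_j\le2n_yn_z$.

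We assume three events, each of probability $1-o(1/n)$. The first is that $|E_j\cap\Gamma|\le3pM_j$ for each $j$. The second is the conclusion of Lemma~\ref{lem:short} for three families described below, which depend on $\Gamma$ only through $N$.

For the third, let $F^*\in\{F-x,F[A]\}$, $E\subseteq E(F^*)$ and $Y\subseteq V(F^*)$. Consider the pairs of maps $\psi,\psi'$ on $V(F^*)$, with $\psi(w),\psi'(w)\in\Omega_w$, which agree on $Y$, take distinct values otherwise, and both send $E$ into $\Gamma$. By Lemma~\ref{lem:del} with $t=\log^2n$, we may delete $O(\log^2n)$ edges so that for all $F^*$, $E$ and $Y$ the number of these pairs is at most
\begin{equation}\label{eq:pairs}
2\cdot4^kp^{2|E|-e_E(Y)}\prod_{w\in Y}n_w\prod_{w\notin Y}n_w^2,
\end{equation}
where $e_E(Y)$ counts the edges of $E$ inside $Y$.

Suppose that $G$ and $(W_y)$ form a counterexample, and remove the deleted edges from $G$. For each edge $yz$, any $U\subseteq W_y$ and $U'\subseteq W_z$ of relative size at least $\eps$ still satisfy
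\begin{equation}\label{eq:Gdense}
e_G(U,U')\ge dp|U||U'|/2.
\end{equation}

A \emph{system} consists of a graph $F^*\in\{F-x,F[A]\}$, parts $W'_y\subseteq W_y$, and a function $g_e$ on $W'_y\times W'_z$ for each edge $e=yz$ of $F^*$. Each edge is either \emph{sparse}, with $g_e=p^{-1}1_G$, or \emph{dense}, with $g_e$ the indicator of some bipartite graph. The \emph{count} of the system is
\[\Lambda=\Bigl(\prod_wn_w\Bigr)^{-1}\sum_\psi\prod_eg_e(\psi(e)),\]
where $\psi$ runs over the maps with $\psi(w)\in W'_w$ for all $w$. We start from the system on $F-x$ with parts $W_y$ and all edges sparse. Its count is less than $\xi$.

\smallskip\noindent\emph{Replacing one edge.}
Let $e=yz$ be either a sparse edge, or an edge of type 2 in a system where all edges of type 2 are dense. We give each vertex $w$ a rate $\sigma_w$ and each edge $e'\ne e$ a rate $\sigma_{e'}$. Sparse edges get rate $\theta$. If $e$ is dense, we use further rates according to the case of Definition~\ref{def:light} satisfied by $F$ (choosing one if both hold).
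\begin{itemize}
\item In case (a), each $w\in Z\setminus e$ which has a neighbour in $Z$ gets rate $\theta p^2$.
\item In case (b), each $w\in Z\setminus e$ and each edge $e'\ne e$ of type 2 gets rate $\theta p$.
\end{itemize}
All other rates are $1$. We round each rate down to the reciprocal of an integer.

Give each $u\in W'_w$ a random label from $[1/\sigma_w]$, and call $u$ \emph{kept} if its label is $1$. For each edge $e'=ww'\neq e$, give each vertex of $W'_w\cup W'_{w'}$ a further label from $[1/\sigma_{e'}]$. A pair in $W'_w\times W'_{w'}$ is \emph{kept} if both its vertices are kept and these further labels agree. All labels are uniform and independent. Put $\sigma(Y)=\prod_{w\in Y}\sigma_w\prod_{e'\subseteq Y,\,e'\ne e}\sigma_{e'}$. Let $\chi(\psi)=1/\sigma(V(F^*))$ if all $\psi(w)$ and all $\psi(e')$ with $e'\ne e$ are kept, and let $\chi(\psi)=0$ otherwise. Then $\Exp\chi(\psi)=1$. If $\psi$ and $\psi'$ agree exactly on $Y$, then $\Exp\chi(\psi)\chi(\psi')=1/\sigma(Y)$.

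For $(u,u')\in W'_y\times W'_z$ define
\[f(u,u')=\Bigl(\prod_{w\notin e}n_w\Bigr)^{-1}\sum_{\psi:\,\psi(y)=u,\ \psi(z)=u'}\ \prod_{e'\ne e}g_{e'}(\psi(e')),\]
and define $\hat f$ in the same way with an extra factor $\chi(\psi)$. Write $\langle h\rangle=(n_yn_z)^{-1}\sum_{u,u'}h(u,u')$, so that $\Lambda=\langle g_ef\rangle$ and $\langle1\rangle\le4$.

\begin{claim}\label{cl:replace}
Let $\lambda>0$ be a constant, let $C$ be large in terms of $\lambda$, and suppose that $\Lambda\le\lambda^2$. Then the labels can be chosen so that the graph $D=\{(u,u'):\hat f(u,u')\le\lambda\}$ has the following properties.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item Replacing $g_e$ by $1_D$ gives a system with count at most $5\lambda$.
\item $\langle g_e(1-1_D)\rangle\le4\lambda$.
\item For each sparse $e'\ne e$ of type $j$, at most $12k^2\theta pM_j$ edges of $G$ are kept. If $e$ is dense, then for each $e'\ne e$ of type 2, at most $4k^2\theta p^2n^2$ pairs are kept.
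\end{enumerate}
\end{claim}

\begin{proof}
Let $E$ be the set of sparse edges other than $e$. Maps which agree exactly on $e$ have uncorrelated values of $\chi$, since $\sigma(e)=1$. So~\eqref{eq:pairs} gives
\[\Exp\langle(\hat f-f)^2\rangle\le2\cdot4^k\sum_{Y\supsetneq e}\Bigl(\sigma(Y)\,p^{e_E(Y)}\prod_{w\in Y\setminus e}n_w\Bigr)^{-1}.\]
The quantity in parentheses is at least $(\theta/2)^{k^2}n^{|Y|-2}p^{c(Y)}$. Here $c(Y)$ is the sum of $|A\cap(Y\setminus e)|$, of $e_E(Y)$, and of the exponents of $p$ in the rates occurring in $\sigma(Y)$. We show that
\begin{equation}\label{eq:cost}
c(Y)\le m(|Y|-2).
\end{equation}
In case (b), each vertex of $Y\setminus e$ and each edge of $F[Y]$ other than $e$ contributes at most $1$. Hence $c(Y)\le(|Y|-2)+(m-1)(|Y|-2)$.

In case (a), charge the edges of $E$ inside $Y$ to the vertices of $Y\setminus e$ as in the proof of~\eqref{eq:m2}. A vertex of $A$ has degree at most $2m-4$ in $F-x$, so it contributes at most $1+(2m-4+2)/2=m$. If $e$ is sparse, a vertex of $Z$ contributes at most $m-\frac12$. If $e$ is dense, the sparse edges at a vertex $w\in Z\setminus e$ all go to $A$, so none of them meets $e$. Then $w$ contributes at most $(2m-3)/2$ if it has no neighbour in $Z$, and at most $2+(2m-4)/2=m$ otherwise. This proves~\eqref{eq:cost}.

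Since $np^m\ge C^m$, we get $\Exp\langle(\hat f-f)^2\rangle\le2\cdot8^k(2/\theta)^{k^2}C^{-m}$. For large $C$, Cauchy--Schwarz gives $\Exp\langle|\hat f-f|\rangle\le\lambda/4$. Also $\Exp\langle g_e\hat f\rangle=\Lambda\le\lambda^2$. An edge of $G$ belonging to a sparse $e'$ is kept with probability at most $\theta$. If $e$ is dense, every other edge of type 2 has an end outside $e$, so its pairs are kept with probability at most $\theta p^2$. By Markov's inequality, some choice of labels satisfies (R3), $\langle|\hat f-f|\rangle\le\lambda$ and $\langle g_e\hat f\rangle\le4\lambda^2$. The last inequality gives (R2). Finally $\langle1_Df\rangle\le4\lambda+\langle|\hat f-f|\rangle\le5\lambda$, which is (R1).
\end{proof}

The graph $D$ is determined by $\lambda$, the parts, the labels, and the values of the other functions $g_{e'}$ on kept pairs. We shall apply the claim a bounded number of times, in a fixed order. By (R1) the values of $\lambda$ can be fixed in advance, and if $\xi$ is small they are all at most $\beta$.

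Call a dense edge $yz$ with graph $D$ \emph{rich} if $e_D(U,U')\ge d_0|U||U'|$ for all $U\subseteq W'_y$ and $U'\subseteq W'_z$ with $|U|\ge\eps|W_y|$ and $|U'|\ge\eps|W_z|$. Suppose that $D$ replaces a sparse edge of type $j$, and that the bound of Lemma~\ref{lem:short}, with $M=M_j$, holds for all the subgraphs $D[U,U']$. Then~\eqref{eq:Gdense} and (R2) give
\[dp|U||U'|/2\le2p\,e_D(U,U')+\beta pM_j+4\lambda pn_yn_z\le2p\,e_D(U,U')+6\beta pn_yn_z.\]
As $\beta n_yn_z\le d|U||U'|/100$, we obtain
\begin{equation}\label{eq:rich}
e_D(U,U')\ge0.22\,d|U||U'|.
\end{equation}

\smallskip\noindent\emph{Stage 1: replace the edges of type 2.}
Let $S$ be the set of edges of $G$ which are kept, for some sparse edge, in some step of this stage. By (R3) we have $|S|\le\theta_0pM_2$. Given the labels, $S$ determines which edges of $G$ were kept in each step. By induction, each new graph is therefore determined by $S$, the parts and the labels. There are $n^{O(n)}=e^{o(pM_2)}$ choices for the parts, the labels and the sets $U,U'$. Let $\cD(S)$ consist of all the graphs $D[U,U']$ which result from these choices. Lemma~\ref{lem:short} applies to this family, so all the new graphs satisfy~\eqref{eq:rich}.

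\smallskip\noindent\emph{Stage 2: replace the edges of type 2 again.}
These edges are now dense. By (R2), each new graph contains all but at most $4\beta n^2\le0.04\,d|U||U'|$ edges of the old one, with $U,U'$ as above. So all these edges are rich.

\smallskip\noindent\emph{Stage 3: replace the edges of type 1.}
Let $S\subseteq E_1$ be the set of edges of $G$ kept for sparse edges in Stages 2 and 3, so that $|S|\le\theta_0pM_1$. For each step of Stage 2, record the values of the other functions of type 2 on the kept pairs. By (R3) this takes at most $4k^6\theta p^2n^2=2k^6\theta pM_1$ bits. These bits, together with $S$, the parts and the labels, determine every graph made in Stage 2. None of the graphs from Stage 1 survives Stage 2, so the same data determine every graph made in Stage 3. Since $n^{O(n)}=e^{o(pM_1)}$, each $S$ gives rise to at most $e^{\theta_0pM_1}$ graphs $D[U,U']$. By Lemma~\ref{lem:short} and~\eqref{eq:rich}, the edges of type 1 become rich.

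\smallskip\noindent\emph{Stage 4: embed $Z$ and replace the edges of type 0.}
All edges meeting $Z$ are now rich. Embed the vertices of $Z$ one at a time into the dense graphs. We do this so that each unembedded $w$ with $j$ embedded neighbours retains at least $d_0^j|W_w|$ candidates. When we embed $w$, richness shows that at most $k\eps|W_w|$ of its candidates would violate this. So there are at least $d_0^k|W_w|/2\ge an_w$ choices at each step.

By averaging, for one of these embeddings the system on $F[A]$ whose parts are the candidate sets has count at most $a^{-k}$ times the count after Stage 3. Replace its edges in turn. Now $S\subseteq E_0$, and all the parts lie in $N$. So there are only $n^{O(pn)}=e^{o(pM_0)}$ choices for the parts, the labels and $U,U'$. As in Stage 1, the edges become rich. Continuing the greedy embedding shows that the final count is at least $a^k$. But for small $\xi$ it is at most $5\beta<a^k$, a contradiction.
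\end{proof}

\section{Proof of the blow-up lemma}\label{sec:proof}

\subsection{Constants, main lemmas and the proof of Theorem~\ref{thm:main}}
Put
\[m'=m-\tfrac13,\qquad m''=m-\tfrac16,\qquad q=n^{-1/m''},\qquad\eta=\tfrac12\bigl(\tfrac1{m''}-\tfrac1m\bigr),\]
\[h=\lceil3m\rceil+1,\qquad k=\lceil6m(\Delta+1)^h\rceil,\qquad\ell=\bigl\lceil6\big/\bigl(\tfrac1{m'}-\tfrac1{m''}\bigr)\bigr\rceil.\]
Let $L$ be given by Lemma~\ref{lem:conf} with input $2\ell$, $k+2$ and $\eta/3$. Set $d_1=d/4$ and
\[\mu=\frac{\alpha d_1^\Delta}{20\kappa(\Delta+1)^3(\Delta_{R'}+1)^3},\qquad c=\frac{d_1^\Delta\mu}2,\qquad c'=\Bigl(\frac{d_1^\Delta}8\Bigr)^{L\Delta},\qquad\rho=\frac{cc'}4.\]
Let $\eps_0\le1$ be given by Lemma~\ref{lem:count} with input $m$, $k$ and $d_1$, and put $\eps_1=c\eps_0/(4k)$. Choose $\eps$ sufficiently small in terms of all these constants.

Given $r_1$, choose $\zeta\ll\eps/r_1$ and then $\beta\ll\zeta$. Put $\theta=\theta_0(\beta)/4$, $p_1=\theta p$ and $k'=k(\Delta+1)$. Finally let $C$ be large. In $O(\zeta n)$ the implied constant depends only on $\Delta$ and $m$, so any set of this size has fewer than $\eps|V_i|$ elements.

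The first main lemma provides the sparse graph $G_1$.

\begin{lemma}[Sparsification lemma]\label{lem:sparsify}
A.a.s.\ $\Gamma$ has the following property. For all $G$ and $H$ as in Theorem~\ref{thm:main} there is $\Gamma_1\subseteq\Gamma$ such that, with $G_1=G\cap\Gamma_1$, the following hold.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item We have $e(\Gamma_1)\le p_1n^2$. With $p_1$ in place of $p$, the graph $\Gamma_1$ satisfies the conclusion of Lemma~\ref{lem:count} for $d_1$ and $\gamma=cd/(16k\kappa r_1)$, and that of Lemma~\ref{lem:gnp}(b) for $\gamma=k'\zeta$.
\item For each $ij\in E(R)$ the pair $(V_i,V_j)$ is $(\eps_1,d_1,p_1)$-regular in $G_1$.
\item If $v$ hosts $x$, then $\deg_{G_1}(v;V(y))\ge d_1p_1|V(y)|$ for all $y\in N_H(x)$. Moreover, the pairs of Definition~\ref{def:host}, with $N_{G_1}$ in place of $N_\Gamma$, are $(\eps_1,d_1,p_1)$-regular in $G_1$.
\end{enumerate}
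\end{lemma}

\begin{proof}
Keep each edge of $\Gamma$ independently with probability $\theta$. The resulting graph $\Gamma_1$ is distributed as $G(n,p_1)$. So a.a.s.\ $\Gamma$ is such that (S1) holds with conditional probability at least $1/2$. Fix such a $\Gamma$, and then $G$ and $H$. We show that (S2) and (S3) hold with probability $1-o(1)$.

The degree bounds follow from Chernoff's inequality. If $v$ hosts $x$ and $y\in N_H(x)$, then $N_G(v;V(y))$ contains at least a $d/4$ fraction of $N_\Gamma(v;V(y))$. By slicing, the pairs of Definition~\ref{def:host} with $N_G$ in place of $N_\Gamma$ are $(4\eps/d,d,p)$-regular in $G$. Given their sizes, the sets $N_{G_1}(v;V_j)$ for $j\in[r]$ are independent uniform subsets of the sets $N_G(v;V_j)$. We apply Theorem~\ref{thm:GKRS} once or twice to each of the $O(n)$ pairs. It shows that a.a.s.\ all the pairs in (S3) are $(\eps_1,d,p)$-regular in $G$.

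Finally, $p^2n/\log^2n\to\infty$. So by Chernoff's inequality and a union bound, a.a.s.\ all disjoint sets $U,W$ of size at least $pn/\log n$ with $e_G(U,W)\ge dp|U||W|/2$ satisfy $e_{G_1}(U,W)\ge d_1p_1|U||W|$. This gives the required regularity in $G_1$.
\end{proof}

The second main lemma is deterministic, and we prove it in the remaining subsections.

\begin{lemma}[Embedding lemma]\label{lem:embed}
Let $G$ and $H$ be as in Theorem~\ref{thm:main}, let $\Gamma$ satisfy Lemma~\ref{lem:gnp}(a), and let $\Gamma_1$ and $G_1$ satisfy \textup{(S1)--(S3)}. Let $K\supseteq G$ be a graph with
\begin{equation}\label{eq:K}
e_K(U,W)\ge\frac{e_G(U,W)}{2p}-\beta n^2\qquad\text{for all disjoint }U,W.
\end{equation}
Let $\cB$ be a family of non-empty sets of pairs with $\sum_{B\in\cB}q^{|B|}\le n^{-\eta}qn^2$. Then $\varphi_0$ extends to an embedding $\varphi$ of $H$ into $K$, mapping each $X_i$ onto $V_i$, such that $\varphi(E(H))\setminus E(G_1)$ contains no member of $\cB$.
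\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $V(H)\subseteq[n]$. Given $H$, the two partitions, $\varphi_0$ and a graph $G_1$, define a hypergraph $\cH$ on $E(K_n)$ as follows. Its edges are the sets $\varphi(E(H))\setminus E(G_1)$, where $\varphi$ runs over the bijections which extend $\varphi_0$ and map each $X_i$ onto $V_i$. Apply Theorem~\ref{thm:CC} to $\cH$ with $q$ and $\delta=n^{-\eta}$. The fingerprints have size $o(pn^2)$.

For each set $S$ of at most $2\theta pn^2$ pairs, let $\cD(S)$ consist of all graphs $K[U,W]$, where $K$ is a container obtained in this way with both $G_1$ and the fingerprint inside $S$. Then $|\cD(S)|\le4^{|S|}n^{O(n)}\le e^{4\theta pn^2}$. For larger $S$ let $\cD(S)$ be empty. A.a.s.\ $\Gamma$ satisfies Lemma~\ref{lem:short} for this family, with $M=n^2$, as well as Lemmas~\ref{lem:gnp}(a) and~\ref{lem:sparsify}.

Suppose that $G$ and $H$ satisfy the hypotheses but the embedding does not exist. Take $G_1$ from Lemma~\ref{lem:sparsify}. Then $E(G)$ is independent in $\cH$, so we obtain a fingerprint, a container $K\supseteq G$ and a family $\cB$. Let $S$ be the union of the fingerprint and $E(G_1)$. Lemma~\ref{lem:short} gives $e_G(U,W)\le2p\,e_K(U,W)+\beta pn^2$, which implies~\eqref{eq:K}. Now Lemma~\ref{lem:embed} yields an edge of $\cH$ inside $K$ which contains no member of $\cB$. This contradicts Theorem~\ref{thm:CC}.
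\end{proof}

\subsection{Exceptional vertices, gadgets and buffers}
We begin the proof of Lemma~\ref{lem:embed}. By~\eqref{eq:K} and (B2), for $ij\in E(R)$ all subsets of $V_i$ and $V_j$ of relative size at least $\eps$ span density at least $d_1$ in $K$. Hence:
\begin{enumerate}[label=(K)]
\item if $ij\in E(R)$, $W\subseteq V_j$ and $|W|\ge\eps|V_j|$, then at most $\eps|V_i|$ vertices of $V_i$ have fewer than $d_1|W|$ neighbours in $W$ in the graph $K$.
\end{enumerate}

We regard each $B\in\cB$ as a graph without isolated vertices. It is \emph{small} if $|B|\le\ell$, and \emph{large} otherwise. The set $Q$ of \emph{exceptional} vertices consists of
\begin{itemize}
\item the vertices of $V_0$;
\item the vertices $u\in V_i$ with $\deg_K(u;V_j)<d_1|V_j|$ for some $j$ such that $H$ has an edge between $\tX_i$ and $X_j$;
\item the vertices $u$ of $G$ for which the sum of $q^{|B|}$ over the small $B$ containing $u$ exceeds $n^{-\eta/2}qn$.
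\end{itemize}
There are $o(n)$ vertices of the third kind. If $U$ is the set of vertices of the second kind for given $i$ and $j$, then $e_G(U,V_j)\ge\frac23dp|U||V_j|$ by (B2). So~\eqref{eq:K} gives $|U|\le12\beta\kappa r_1n/d$. Thus $|Q|\le\zeta n$.

Assign to each $v\in Q$ a \emph{root} $x_v\in V(H)$. For $v\in V_0$ this is $\varphi_0^{-1}(v)$. For $v\in V_i$ we choose $x_v\in\tX_i$ greedily, so that all roots have pairwise distance at least $16k\Delta$. In both cases $v$ hosts $x_v$.

The \emph{gadget} $P_v$ is a set $P\subseteq V(H)$ which maximises $e(P)-m'|P|$ among the sets containing the ball of radius $h$ around $x_v$. By~\eqref{eq:m2}, every $Y\subseteq V(H)$ has $e(Y)\le(m-\frac12)|Y|=(m'-\frac16)|Y|$. It follows that $P_v$ is connected and $|P_v|\le k$. So distinct gadgets are at distance at least $14k\Delta$. The \emph{boundary} of $P_v$ consists of its vertices with a neighbour outside $P_v$. These are at distance at least $h$ from $x_v$.

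If $\cP$ is a union of gadgets and $Y$ is a connected set disjoint from $\cP$, then
\begin{equation}\label{eq:closed}
e(Y)+e(Y,\cP)\le m'|Y|.
\end{equation}
Indeed, suppose that $Y$ is adjacent to $j$ of these gadgets. If $j=0$ the bound is immediate, and if $j=1$ it follows from maximality. If $j\ge2$, then $Y$ contains at least $6k\Delta$ vertices within distance $6k\Delta$ of each of the $j$ gadgets. So $|Y|\ge6jk\Delta$ and $e(Y,\cP)\le jk\Delta\le|Y|/6$, as required.

Next choose \emph{buffer} sets $\Xb_i\subseteq\tX_i$ of size $2\mu|X_i|$, so that buffer vertices are at distance at least four from each other and from all gadgets. This can be done greedily. By (B1), a path of length at most three between $\tX_i$ and $\tX_j$ goes along $R'$. So at most $2\mu\kappa(\Delta+1)^3(\Delta_{R'}+1)^3|X_i|+O(\zeta n)<\alpha|X_i|/2$ vertices of $\tX_i$ are ever excluded.

Finally, split each $V_i$ arbitrarily into a \emph{reserve} $\Vr_i$ of size $\mu|V_i|$ and the remainder $\Vm_i$.

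\subsection{Conflicts}
The embedding will be assembled from two kinds of \emph{elements}, each a partial map from $V(H)$ to $V(G)$. Let $\omega=\log^2n$.
\begin{itemize}
\item An \emph{ordinary element} sends one vertex $y$ to a vertex $u\notin Q$. Its weight is $\omega/n$.
\item A \emph{gadget element} is an embedding of $H[P_v]$ into $G_1$ which sends $x_v$ to $v$. Its weight is $\omega n^{1-|P_v|}p^{-e(P_v)}$.
\end{itemize}
A \emph{slot} is the set of ordinary elements with a given $y$, or the set of gadget elements with a given $v$. A \emph{column} is the set of ordinary elements with a given $u$. The slots and columns are our classes.

Let $\sigma$ be a set of elements with disjoint domains and disjoint images. We call $\sigma$ a \emph{$B$-conflict} if every element of $\sigma$ has a vertex of $B$ in its image, and every edge of $B$ is the image of an edge of $H$ whose ends lie in different elements of $\sigma$. In that case $|\sigma|\le2|B|$, and each vertex of $B$ in the image of a gadget element is the image of a boundary vertex.

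\begin{claim}\label{cl:weights}
\begin{enumerate}[label=\textup{(\alph*)}]
\item For each class, the $B$-conflicts with $B\in\cB$ small which meet the class have total weight at most $n^{-\eta/3}$.
\item The $B$-conflicts with $B\in\cB$ large have total weight at most $1/n$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $S\subseteq P_v\setminus\{x_v\}$. By Lemma~\ref{lem:gnp}(a), and since $p\ge q$, the elements for $P_v$ with prescribed values on $S$ have total weight at most
\begin{equation}\label{eq:marg}
(\log n)^{O(1)}\max_{S\cup\{x_v\}\subseteq Y\subseteq P_v}n^{1-|Y|}q^{-e(Y)}.
\end{equation}

Let $F\subseteq H$ be connected with $j$ marked roots, and put $\Phi(F)=n^{j-v(F)}q^{-e(F)}$. If $F$ has an edge, then~\eqref{eq:m2} gives $n^{v(F)}q^{e(F)}\ge qn^2\cdot n^{(v(F)-2)/(3m)}$. This has two consequences.
\begin{enumerate}[label=(\roman*)]
\item If $j\le1$ then $\Phi(F)\le1$, and if $j=0$ then $\Phi(F)\le1/n$.
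\item Suppose that $F$ has an edge, and that each marked root is joined to the boundary of its gadget by a path in $F$ inside the gadget. Then $\Phi(F)\le1/(qn^2)$. Indeed, if $j\ge1$ then $v(F)\ge j(h+1)$, so $v(F)-2\ge3mj$.
\end{enumerate}
In particular, if $S$ is a single boundary vertex, then~\eqref{eq:marg} is at most $(\log n)^{O(1)}/n$. To see this, apply (i) or (ii) to the component of $H[Y]$ containing that vertex, and (i) to the other components.

\smallskip
(a) Fix a small $B$ and a slot. Group the $B$-conflicts meeting the slot according to the map $V(B)\to V(H)$ inverse to the conflict, and the set of gadgets used. Let $H_B\subseteq H$ be the preimage of $B$. For each gadget $P_v$ used, apply~\eqref{eq:marg} with $S=V(H_B)\cap P_v$, and let $Y_v$ attain the maximum. Let $F$ be the union of $H_B$ and the graphs $H[Y_v]$, with the roots of these gadgets marked. This union is edge-disjoint. So the group has total weight at most
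\[(\log n)^{O(1)}q^{|B|}\prod_{F'}\Phi(F'),\]
where $F'$ runs over the components of $F$. A component with no edge of $H_B$ lies in one gadget, so (i) applies to it. The other components, say $t$ in number, satisfy the hypothesis of (ii).

All components have bounded size, and one of these $t$ components meets the domain of the slot. So there are $O(n^{t-1})$ groups with a given $t$. As $qn\ge1$, the $B$-conflicts meeting the slot have total weight at most
\[(\log n)^{O(1)}q^{|B|}\sum_{t\le\ell}n^{t-1}(qn^2)^{-t}\le(\log n)^{O(1)}\frac{q^{|B|}}{qn^2}.\]
Summing over $B$ gives $n^{-\eta+o(1)}$. A $B$-conflict meeting the column of $u\notin Q$ has $u\in V(B)$ and meets one of at most $n$ ordinary slots. By the definition of $Q$, these conflicts have total weight at most $n^{-\eta/2+o(1)}$.

\smallskip
(b) Fix $B$ and let $b=|B|$. There are at most $4^b$ choices for the set $T$ of vertices of $B$ covered by gadget elements. Go through $T$, and for each vertex not yet covered choose a gadget element which sends a boundary vertex to it. The possible choices have total weight at most $|Q|k(\log n)^{O(1)}/n\le(\log n)^{O(1)}$.

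It remains to choose the ordinary elements. Let $J$ be a component of $B-T$. If $J$ is adjacent to $T$, its preimage can be chosen in at most $\Delta^{|J|}$ ways, and by~\eqref{eq:closed} at most $m'|J|$ edges of $B$ meet $J$. Otherwise there are at most $n\Delta^{|J|}$ choices, and by~\eqref{eq:m2} at most $m'(|J|-1)$ edges meet $J$. Each choice has weight $(\omega/n)^{|J|}$. Every edge of $B$ meets some $J$, because distinct gadgets are not adjacent. Hence the $B$-conflicts have total weight at most
\[\bigl((\log n)^{O(1)}n^{-1/m'}\bigr)^b.\]
For $b>\ell$ this is at most $n^{-3}q^b$, and summing over $B$ proves (b).
\end{proof}

By Claim~\ref{cl:weights}(a) we may apply Lemma~\ref{lem:conf} to the family $\cC$ of all $B$-conflicts with $B\in\cB$ small. Let $\cC'$ be the resulting family.

\subsection{The random greedy algorithm}
We build a partial embedding $\varphi$ from \emph{accepted} elements. Each step concerns one slot and has a set of \emph{options} in it. We draw $L$ distinct options uniformly at random and add them to a set $\cL$. We accept one of them which, together with the elements accepted earlier, contains no member of $\cC'$. If there is none, the algorithm halts.

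A vertex of $G$ is \emph{free} if it is unused and not in $Q$. For an unembedded $y\notin X_0$, let $C(y)$ be the set of vertices of $V(y)$ adjacent in $K$ to the images of all embedded neighbours of $y$. We maintain the invariant
\begin{equation}\label{eq:inv}
|C(y)\cap\Vr(y)|\ge d_1^{\,j}\mu|V(y)|\ge2c|V(y)|,
\end{equation}
where $j$ is the number of embedded neighbours of $y$.

In an \emph{ordinary step} for $y$ we use $\Vm(y)$ if it contains at least $c|V(y)|$ free vertices of $C(y)$. Otherwise $y$ \emph{overflows} and we use $\Vr(y)$. The options send $y$ to a free vertex of $C(y)$ in the chosen set, in such a way that~\eqref{eq:inv} is preserved. The algorithm halts if more than $\rho|X_i|$ vertices of some $X_i$ overflow.

Until then, at most $\rho|V_i|+O(\zeta n)$ vertices of $\Vr_i$ are not free. So by~\eqref{eq:inv} the reserve contains at least $c|V(y)|$ free vertices of $C(y)$. By (K), at most $\Delta\eps|V(y)|$ vertices would violate~\eqref{eq:inv}. Every ordinary step therefore has at least $c|V(y)|/2$ options.

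\smallskip\noindent\emph{Phase 1: covering $Q$.}
While $Q$ has unused vertices, choose an unused $v\in Q$ with the largest number of used $\Gamma_1$-neighbours. This order is taken from the procedure for poor vertices in~\cite{ABHKP}. If $P_v=\{x_v\}$, we simply put $\varphi(x_v)=v$. Otherwise we first embed the vertices outside $P_v$ which are adjacent to it, by ordinary steps. We then embed $P_v$ in one step. The options are the gadget elements which send each $y\in N_H(x_v)$ to an unused vertex of $N_{G_1}(v;V(y))$, and each other $z\ne x_v$ to a free vertex of $C(z)\cap\Vr(z)$.

Neighbours of $x_v$ are not on the boundary, so all edges leaving $P_v$ are mapped into $K$. Also this step changes no set $C(y)$ with $y\notin P_v$. If a vertex of $Q$ is used by the gadget of another vertex, then its own gadget is never used, and the vertices of that gadget are later embedded by ordinary steps. This does not happen for vertices of $V_0$.

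\begin{claim}\label{cl:gadget}
The step for $P_v$ has $\Omega\bigl(n^{|P_v|-1}p^{e(P_v)}\bigr)$ options.
\end{claim}
\begin{proof}
Each round of Phase 1 uses at most $k'$ vertices, so at most $k'\zeta n$ are used in total. Let $t=\lceil1/(k'\zeta p_1)\rceil$. Suppose that $v$, when chosen, has more than $10k'\zeta p_1n+k't$ used $\Gamma_1$-neighbours. Then it had more than $10k'\zeta p_1n$ at the start of each of the previous $t$ rounds. So did the $t$ vertices chosen in those rounds, which contradicts (S1).

Since $t=o(p_1n)$, it follows from (S3) that at least half of each set $N_{G_1}(v;V(y))$ is unused. Each other $z\in P_v\setminus\{x_v\}$ has at least $c|V(z)|$ permitted images. Taking these sets in order of increasing size, we can pass to disjoint subsets, each retaining at least a $1/(2k)$ fraction. By (S2), (S3) and slicing, the subsets form $(\eps_0,d_1,p_1)$-regular pairs in $G_1$ along the edges of $H[P_v]-x_v$. The claim follows from (S1) and Lemma~\ref{lem:count}.
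\end{proof}

By~\eqref{eq:m2} this number tends to infinity, so $L$ options can be drawn.

\smallskip\noindent\emph{Phase 2.}
For each buffer vertex $x$ in turn, embed the vertices of $N_H(x)$ consecutively by ordinary steps.

\smallskip\noindent\emph{Phase 3.}
Embed all remaining non-buffer vertices by ordinary steps.

\smallskip\noindent\emph{Phase 4.}
For each buffer vertex $x$ and each free $u\in C(x)$, add the element $x\mapsto u$ to $\cL$ with probability $\omega/n$, independently. We shall complete the embedding from these elements.

\smallskip
Each slot is treated at most once. When it is treated, any given $j$ of its elements all enter $\cL$ with conditional probability at most the product of their weights. For Phases 1--3 this holds because $L$ divided by the number of options is at most the weight of an option. Multiplying conditional probabilities shows that $\cL$ is $\pi$-spread for our weights. By Lemma~\ref{lem:conf} and Claim~\ref{cl:weights}(b), a.a.s.\ we have:
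\begin{enumerate}[label=(E\arabic*)]
\item each class meets fewer than $L$ members of $\cC'$ contained in $\cL$, and $\cL$ contains no $B$-conflict with $B\in\cB$ large.
\end{enumerate}

The next claim corresponds to the main lemma of~\cite{KSS} and the analysis of buffers in~\cite{ABHKP}.

\begin{claim}\label{cl:rga}
A.a.s.\ the following hold for each $i\in[r]$.
\begin{enumerate}[label=\textup{(E\arabic*)},start=2]
\item For each $W\subseteq V_i$ with $|W|\ge\rho|V_i|$, at most $\rho|X_i|$ vertices $y\in X_i$ satisfy $|C(y)\cap W|<d_1^\Delta|W|$ at some time while unembedded.
\item If Phase 2 is completed, then each $u\in V_i\setminus Q$ lies in $C(x)$ for at least $c'\mu|X_i|$ vertices $x\in\Xb_i$.
\end{enumerate}
\end{claim}
\begin{proof}
For (E2), fix $W$ and a set $X'\subseteq X_i$ of more than $\rho|X_i|$ vertices. Call an ordinary step \emph{unlucky} if, for some $y\in X'$ with $|C(y)\cap W|\ge d_1^\Delta|W|$, it leaves less than a $d_1$ fraction of $C(y)\cap W$. Only the at most $\Delta|X'|$ steps for neighbours of $X'$ can be unlucky. By (K), each draws an option which would make it unlucky with conditional probability at most $2L\Delta\eps/c$. If all of $X'$ satisfies the inequality in (E2), then at least $|X'|/\Delta$ steps are unlucky. This has probability at most
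\[2^{\Delta|X'|}(2L\Delta\eps/c)^{|X'|/\Delta}\le8^{-|X_i|}.\]
There are at most $4^{|X_i|}$ choices of $W$ and $X'$.

For (E3), fix $u$ and $x\in\Xb_i$. When we start to embed $N_H(x)$, no vertex within distance two of $x$ is embedded. As $u\notin Q$, each $y\in N_H(x)$ then has $|C(y)\cap N_K(u)|\ge d_1|V(y)|$. Call an option for $y$ \emph{good} if it sends $y$ into $N_K(u)$ and retains at least a $d_1$ fraction of $C(y')\cap N_K(u)$ for every unembedded $y'\in N_H(x)$.

Suppose that the options accepted so far for $N_H(x)$ were good. Then $|C(y)\cap N_K(u)|\ge d_1^\Delta|V(y)|$. By (B1), the number of vertices of $V(y)$ which lie in the reserve or are not free is at most
\[(\mu+2\mu\kappa\Delta\Delta_{R'})|V(y)|+O(\zeta n)\le d_1^\Delta|V(y)|/2.\]
So $y$ does not overflow, and by (K) it has at least $d_1^\Delta|V(y)|/4$ good options. All $L$ options drawn are then good with probability at least $(d_1^\Delta/8)^L$.

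Thus, whatever the history, with probability at least $c'$ either $N_H(x)$ is embedded into $N_K(u)$ or the algorithm halts before it is embedded. Chernoff's inequality and a union bound over $u$ give (E3).
\end{proof}

Under (E1) and (E2) the algorithm does not halt. If none of the $L$ options drawn in a step could be accepted, then $L$ distinct members of $\cC'$ in $\cL$ would meet that slot, contrary to (E1). To bound the overflow, let $W$ be the set of free vertices of $\Vm_i$ at any moment before Phase 4. The buffer vertices are still unembedded, so $|W|\ge2\mu|V_i|-\mu|V_i|-|Q|\ge\mu|V_i|/2$. Each vertex $y\in X_i$ which overflowed earlier had $|C(y)\cap W|<c|V_i|\le d_1^\Delta|W|$ at that time. By (E2) there are at most $\rho|X_i|$ such vertices.

\subsection{Embedding the buffer vertices}
Suppose that Phase 3 has been completed and that the conclusions of (E2) and (E3) hold. All of $Q$ is used, so $V_i$ has exactly $|\Xb_i|$ free vertices. Let $A_i$ be the bipartite graph which joins each $x\in\Xb_i$ to the free vertices of $C(x)$. By~\eqref{eq:inv} and (E3), its minimum degree is at least $cc'|V_i|=4\rho|V_i|$.

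Let $S$ and $T$ be sets on opposite sides of $A_i$ with $|S|+|T|=|\Xb_i|+1$ and $|S|\le|T|$. If $|S|\le2\rho|V_i|$, then each vertex of $S$ has at least $2\rho|V_i|$ neighbours in $T$. Otherwise (E2) gives $e_{A_i}(S,T)\ge d_1^\Delta|S||T|/2$. In both cases $e_{A_i}(S,T)=\Omega(|S|n)$. For each value of $|S|$ there are at most $2n^{2|S|}$ such pairs. Since $\omega=\log^2n$, Chernoff's inequality shows that a.a.s.\ Phase 4 selects more than $2\ell L|S|$ edges between $S$ and $T$, for all $i$ and all such pairs.

Discard every selected edge which lies in a member of $\cC'$ contained in $\cL$. By (E1), each vertex of $A_i$ loses at most $2\ell L$ edges. So an edge remains between every $S$ and $T$ as above, and by Hall's theorem the remaining edges contain a perfect matching of $A_i$. We accept these matchings.

With positive probability all the events above occur. We then have an embedding $\varphi$ of $H$ into $K$ which extends $\varphi_0$ and maps each $X_i$ onto $V_i$. The accepted elements lie in $\cL$ and contain no member of $\cC'$. By Lemma~\ref{lem:conf}(a) and (E1), they contain no $B$-conflict for any $B\in\cB$.

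Suppose that $\varphi(E(H))\setminus E(G_1)$ contains some $B\in\cB$. Edges inside an accepted gadget element are mapped into $G_1$. So the accepted elements whose images meet $V(B)$ form a $B$-conflict, which is impossible. This proves Lemma~\ref{lem:embed}.\qed

\section{Proofs of applications}\label{sec:app}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
Let $\eps$ and $C$ be given by Theorem~\ref{thm:main} for $m=(\Delta+3)/2$, $\Delta_{R'}=\Delta$, $\alpha=1$, $d=1/2$, $\kappa=2$ and $r_1=\Delta+1$. Let $\gamma\ll\eps$. Fix an equipartition $V_1,\dots,V_{\Delta+1}$ of $[n]$. By Chernoff's inequality, a.a.s.\ $\deg_\Gamma(v;V_j)=(1+o(1))p|V_j|$ for all $v$ and $j$, and $e_\Gamma(U,W)=(1+o(1))p|U||W|$ for all disjoint $U,W$ of size at least $pn/\log n$.

Let $G$ be a subgraph as in the theorem, and let $j\ne j'$. Between any set $U$ and a set $W\subseteq V_{j'}$ with $|W|\ge\eps|V_{j'}|$, it omits at most $\gamma pn|U|\le p|U||W|/4$ edges. Between subsets $U\subseteq N_\Gamma(v;V_j)$ and $W\subseteq N_\Gamma(v;V_{j'})$ of relative size at least $\eps$, it omits at most $\gamma p^3n^2\le p|U||W|/4$ edges. So all the regularity and degree conditions in (B2) hold with $R=R'=K_{\Delta+1}$.

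By the Hajnal--Szemer\'edi theorem~\cite{HS}, each $H\in\cH(n,\Delta)$ has a partition into independent sets $X_i$ with $|X_i|=|V_i|$. Apply Theorem~\ref{thm:main} with $\tX_i=X_i$ and $X_0=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
We use the following result of~\cite{ABKNP}, on which~\cite{LN} also relies. For each $\gamma'>0$ there is $c_0>0$ such that, if $n^{-1/3}\le p=o(1)$ and $b\le c_0/p$, then Maker has the following randomised strategy. Against any fixed strategy of Breaker, she generates $\Gamma=G(n,p)$ and a.a.s.\ claims a spanning subgraph $G\subseteq\Gamma$ with $\delta(G)\ge(1-\gamma')pn$ and $e(G[N_\Gamma(v)])\ge(1-\gamma')p^3n^2/2$ for every $v$.

Take $\gamma$ and $C\ge1$ from Theorem~\ref{thm:univ}, and put $\gamma'=\gamma/2$ and $p=Cn^{-2/(\Delta+3)}$. A.a.s.\ all degrees in $\Gamma$ are $(1+o(1))pn$, and all neighbourhoods span $(1+o(1))p^3n^2/2$ edges. So a.a.s.\ $G$ is $\cH(n,\Delta)$-universal. Thus Breaker has no winning strategy. The game is finite and has no draws, so Maker has one.
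\end{proof}

\section{Concluding remarks}\label{sec:concl}

\subsection{Optimality}
The construction in part (a) below is the one indicated in~\cite{ABHKP}. Part (c) concerns the image restrictions of~\cite{ABHKP}. These confine a vertex $x$ to the common neighbourhood of a set $J_x$ of vertices outside $G$. It is required that $|J_x|+\deg_H(x)\le\Delta$, and that these neighbourhoods have typical sizes and form regular pairs along the edges of $H$.

\begin{proposition}
In each of the following cases, for every $\eps>0$ there is $c>0$ such that, for infinitely many $n$, the conclusion fails with probability at least $1/3$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Theorem~\ref{thm:main} for maximum degree $\Delta\ge3$ and $p=cn^{-2/(\Delta+3)}$.
\item Theorem~\ref{thm:main} for $2$-degenerate graphs and $p=cn^{-1/3}$.
\item The blow-up lemma for $G(n,p)$ of~\cite{ABHKP}, with its image restrictions, for $\Delta\ge3$ and $p=cn^{-1/\Delta}$.
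\end{enumerate}
\end{proposition}
\begin{proof}
In each case we take $d=1/2$, and by Markov's inequality we delete at most twice the expected number of edges with probability at least $1/2$.

(a) Fix $v$, and delete one edge from each copy of $K_\Delta$ in $N_\Gamma(v)$. The expected number of copies is at most $n^\Delta p^{\binom{\Delta+1}2}=c^{(\Delta+3)(\Delta-2)/2}p^3n^2$. A.a.s.\ each vertex loses at most $2p^2n=o(pn)$ edges, as this bounds its codegree with $v$. For small $c$, the proof of Theorem~\ref{thm:univ} shows that (B2) holds. But there is no $K_{\Delta+1}$-factor. This also shows that Theorem~\ref{thm:univ} is sharp.

(b) Let $|V_2|=|V_3|=|V_4|=2|V_1|$. Let $R'$ have edges $12$, $23$ and $24$, and let $R=R'+34$. Let $H$ consist of $|V_1|$ disjoint copies of $R$ together with isolated vertices in $X_2$, $X_3$ and $X_4$. Put $\tX_1=X_1$, and let the other sets $\tX_i$ consist of the isolated vertices. Fix $v\in V_1$, and delete all edges between $V_3$ and $V_4$ which form a triangle with a vertex of $N_\Gamma(v;V_2)$. The expected number of these is at most $n^3p^4=c^3pn^2$, so $(V_3,V_4)$ stays regular. The hosting conditions do not involve these edges, and $v$ cannot be covered.

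(c) Take disjoint sets $J_1,J_2,J_3$ of size $\Delta-2$, and split the other vertices into equal parts $V_1,V_2,V_3$. Let $U_i$ be the common neighbourhood of $J_i$ in $V_i$. A.a.s.\ it has size $(1+o(1))s$, where $s=p^{\Delta-2}|V_i|$ and $ps/\log n\to\infty$. Given these sets, the expected number of triangles across $U_1,U_2,U_3$ is $(1+o(1))p^3s^3\le c^\Delta ps^2$. Delete one edge from each. For small $c$, the pairs $(U_i,U_j)$ and $(V_i,V_j)$ stay regular. Let $H$ be a triangle $x_1x_2x_3$ together with isolated vertices, which serve as buffers. Take $R=K_3$ and $R'$ empty, and restrict $x_i$ to $U_i$ with $J_{x_i}=J_i$. All the hypotheses hold, but there is no embedding.
\end{proof}

So the answer to the question of~\cite{ABHKP} is yes without image restrictions, or with pinned vertices, and no with the full image restrictions allowed there.

\subsection{Open problems}
We have not improved the case $\Delta=2$, where the bound of~\cite{ABHKP} is within a logarithmic factor of the truth, nor the lemma for bijumbled graphs. For $D$-degenerate graphs, the first moment shows that $p=\Omega(n^{-1/D})$ is necessary, so a gap remains when $D\ge3$. The loss occurs in the rooted counting lemma.

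\begin{problem}
For large $D$, does Theorem~\ref{thm:main} hold for $D$-degenerate graphs of bounded degree when $p\ge n^{-1/D+o(1)}$?
\end{problem}

\begin{problem}
Let $1\le j\le\Delta-2$. Does the blow-up lemma hold for $p\ge Cn^{-2/(\Delta+j+2)}$ if arbitrary image restrictions with $|J_x|\le j$ are allowed?
\end{problem}

\end{document}
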